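\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pr}{\mathbf{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Measure rigidity without entropy]{Measure rigidity without entropy for
subexponential sequences of coprime multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Furstenberg's measure rigidity conjecture, with no entropy condition,
for every subexponentially growing sequence of pairwise coprime integers: a
non-atomic probability measure on the circle which is invariant under
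multiplication by all of them is Lebesgue measure. The semigroup generated by
such a sequence may have fewer than $\exp((\log N)^{1/2+\epsilon})$ elements up
to $N$, while the theorem of Einsiedler and Fish needs a power of $N$. As in the
work of Host, Hochman and Fishbein, we bound orbit averages of a character by
passing to conditional measures. Positive entropy is replaced by a proof that
these measures contain additive cubes of every dimension. We also deduce
cancellation in certain exponential sums over multiplicative subgroups.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Definitions and notation}

We identify $\T=\mathbb{R}/\Z$ with $[0,1)$ and write $\|x\|$ for the distance
from $x$ to $0$ in $\T$. Put $e(x)=\exp(2\pi ix)$ and $T_gx=gx\bmod1$. Unless
stated otherwise, a measure is a Borel probability measure on $\T$. Its Fourier
coefficients are $\hat\mu(m)=\int e(mx)\,d\mu(x)$.

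Let $\Sigma$ be a set of positive integers. A measure is
\emph{$\Sigma$-invariant} if it is $T_g$-invariant for every $g\in\Sigma$. We
call $\Sigma$ \emph{rigid} if Lebesgue measure is the only non-atomic
$\Sigma$-invariant measure. Replacing $\Sigma$ by the multiplicative semigroup
that it generates does not change either notion.

Let $\A_N$ be the partition of $[0,1)$ into the intervals $[j/N,(j+1)/N)$, and
let $\A_N(x)$ be the interval containing $x$. Given a measure $\mu$, we denote by
$\mu_N$ the distribution of $\lfloor Nx\rfloor$ on $\Z/N\Z$ and by
\[
\iota_N(x)=-\log\mu(\A_N(x))
\]
the \emph{information} of $x$ at scale $1/N$.

Let $Q_1,\dots,Q_K$ be pairwise coprime divisors of $N$. A
\emph{$(Q_1,\dots,Q_K)$-cube} in $\Z/N\Z$ is a set
\[
\{z+\omega_1u_1+\dots+\omega_Ku_K:\ \omega\in\{0,1\}^K\}
\]
in which each $u_i$ is a non-zero element of $(N/Q_i)\Z/N\Z$.

\subsection{Background}

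Furstenberg \cite{Fu} proved that if a semigroup of positive integers contains
two multiplicatively independent elements, then every irrational point of $\T$
has a dense orbit. The measure rigidity conjecture named after him asserts that
every such semigroup is rigid. See \cite{Ta} for a survey.

Most of what is known assumes positive entropy. Under that assumption the
conjecture was proved by Rudolph \cite{Ru} and Johnson \cite{Jo}. Host
\cite{Host} gave a pointwise version, which Hochman and Shmerkin \cite{HS}
extended to all independent pairs. Hochman \cite{Ho1} found a short Fourier
analytic proof, and Fishbein \cite{Fi} adapted it to obtain rigidity for an
integer paired with a $\beta$-map. For recent work on density of orbits in zero
entropy see \cite{Ho2}.

Without an entropy assumption, the best general theorem that we know is due to
Einsiedler and Fish \cite{EF}. It says that a semigroup $\Sigma$ is rigid if it
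has \emph{polynomial growth}, meaning that
\[
|\Sigma\cap[1,N]|\ge N^{\alpha}\qquad\text{for some $\alpha>0$ and all large }N.
\]
Their proof shows that such growth forces positive entropy and then applies the
Rudolph--Johnson theorem. Huang \cite{Hu} obtained rigidity results for some
much thinner semigroups, but these are built from multipliers $p^j+l$, and the
proofs depend on this additive form. The following case of Furstenberg's
conjecture has, to our knowledge, remained open.

\begin{problem}\label{prob}
Can a growth condition force rigidity below the range of polynomial growth? For
instance, is every set of primes with at least $(\log N)^2$ elements up to $N$,
for all large $N$, rigid?
\end{problem}

\subsection{Results}

We first describe the strategy. It starts from the one used in \cite{Fi},
following \cite{Ho1}. By invariance, $\hat\mu(m)$ is the mean of any average of
$e(m\sigma x)$ over multipliers $\sigma$. One replaces the point $x$ by a
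conditional measure, discards the phase, and uses the variation of $\sigma$ to
make what remains small. Positive entropy serves to ensure that the conditional
measures are spread out.

In zero entropy, conditioning on the infinite past leaves only point masses. We
therefore condition on a finite amount of information and argue as follows.
\begin{enumerate}
\item We show that invariance under many multipliers makes $\iota_N$ much larger
than $\sqrt{\log N}$.
\item We take $N$ to be a product of about $\sqrt{\log N}$ coprime multipliers,
so that none of them carries a noticeable share of $\iota_N$. We reveal the
residues of $\lfloor Nx\rfloor$ in a random order. A supermartingale argument
finds a stretch of time in which information arrives at a constant rate. There
the conditional measure is close enough to a product to contain cubes.
\item The average of a character over a cube is, up to a phase, a product of
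cosines. We show that a suitable random multiplier makes this product small.
\end{enumerate}

From now on $2\le g_1<g_2<\cdots$ is a sequence of integers such that
\begin{equation}\label{cond}
\gcd(g_i,g_j)=1\ \text{ for }i\ne j,\qquad\text{and}\qquad
\lim_{n\to\infty}\frac{\log g_n}{n}=0,
\end{equation}
and $\Sigma$ is the semigroup generated by $1$ and the $g_n$. Our main result is
proved in Section \ref{sec:main}.

\begin{thm}\label{thm:main}
Every sequence satisfying \eqref{cond} is rigid. That is, a non-atomic measure
which is invariant under $T_{g_n}$ for all $n$ is Lebesgue measure.
\end{thm}

This answers both questions in Problem \ref{prob} affirmatively. Indeed, a set
$\mathcal P$ of primes is rigid as soon as
$|\mathcal P\cap[1,N]|/\log N\to\infty$. Any semigroup containing a sequence as
in \eqref{cond} is of course rigid too.

In Section \ref{sec:explore} we check that $\Sigma$ may have fewer than
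$\exp((\log N)^{1/2+\epsilon})$ elements up to $N$. We also check that, among
semigroups generated by pairwise coprime integers, Theorem \ref{thm:main}
contains the theorem of \cite{EF}. It does not contain that theorem for
semigroups with no large coprime family. It says nothing about finitely
generated semigroups, so the $\times2\times3$ conjecture itself stays open.

The second step of the strategy is the following statement, proved in Section
\ref{sec:cubes}.

\begin{thm}\label{thm:cubes}
There is an absolute constant $c_0>0$ with the following property. Let $\mu$ be
a non-atomic $\Sigma$-invariant measure and let $K,W,n_0$ be positive integers.
Then there are pairwise coprime $D,Q_1,\dots,Q_K\in\Sigma$, all coprime to
$g_1\cdots g_{n_0}$ and satisfying $W\le Q_i\le D^{1/W}$, such that for
$N=DQ_1\cdots Q_K$ every set $E\subset\Z/N\Z$ with $\mu_N(E)\ge1-c_0$ contains a
$(Q_1,\dots,Q_K)$-cube.
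\end{thm}

Two consequences are derived in Section \ref{sec:cor}.

\begin{cor}\label{cor:class}
Every $\Sigma$-invariant measure is a convex combination of Lebesgue measure and
a measure carried by the rationals.
\end{cor}

\begin{cor}\label{cor:sums}
Let $q_k\to\infty$ be integers and let $H_k$ be a subgroup of
$(\Z/q_k\Z)^\times$ that contains $g_1,\dots,g_{n_k}$. If
$n_k/\log\log q_k\to\infty$, then
\[
\max_{\gcd(a,q_k)=1}\ \frac1{|H_k|}\Bigl|\sum_{h\in H_k}e(ah/q_k)\Bigr|
\longrightarrow0 .
\]
\end{cor}

The estimates of \cite{BGK} give a power saving in such sums for prime moduli,
but they assume $|H_k|\ge q_k^\delta$. No such assumption is made here.

\subsection{Sources of the ideas}

The overall scheme is that of \cite{Ho1,Fi}. Conditioning on the fibres
$\{x+j/Q\}$ goes back to Host \cite{Host}. The count of separated images in
Lemma \ref{lem:info} is the one in \cite{EF}. Revealing random coordinates to
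make the others nearly independent is known as pinning or correlation rounding
\cite{Mo,RT}. Its outcome here is a finite-scale analogue of the product
structure of conditional measures found by Einsiedler and Katok \cite{EK}. Lemma
\ref{lem:box} is a form of a theorem of Erd\H{o}s \cite{Er}. We prove everything
we need, and do not use the Rudolph--Johnson theorem.

\section{Preliminaries}

\subsection{Moving a point away from the rationals}

Let $L\ge L_*:=\max(1,\log g_1)$ and put $R(L)=\#\{n:g_n\le e^L\}$. For each
$g_n\le e^L$ take its largest power not exceeding $e^L$, and let $\HH_L$ be the
set of these powers. It consists of $R(L)$ pairwise coprime elements of $\Sigma$
lying in $(e^{L/2},e^L]$. Condition \eqref{cond} gives $R(L)/L\to\infty$. Hence
\begin{equation}\label{eq:kappa}
\kappa(L):=\sum_{j\ge0}\frac1{R\bigl((9/8)^jL\bigr)}
\qquad\text{satisfies}\qquad L\,\kappa(L)\to0\quad(L\to\infty).
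\end{equation}

For a positive integer $M$, let $d_M(y)$ be the distance from $y\in\T$ to the
rationals with denominator at most $M$. Thus $d_1(y)=\|y\|$.

\begin{lem}\label{lem:step}
Let $L\ge L_*$ and $M\le e^L$. If $d_M(y)\ge e^{-9L/2}$, then
$d_M(hy)\ge e^{-4L}$ for all but at most $1+2\log_2M$ of the $h\in\HH_L$.
\end{lem}

\begin{proof}
Regard $y$ as a real number, and call $h\in\HH_L$ bad if $d_M(hy)<e^{-4L}$. For
bad $h$ there is a fraction $\rho_h=a/(qh)$ with $1\le q\le M$ and
$|y-\rho_h|<e^{-4L}/h$. If $h$ and $h'$ are both bad, then
\[
|\rho_h-\rho_{h'}|<\frac{e^{-4L}(h+h')}{hh'}\le\frac1{M^2hh'},
\]
so $\rho_h=\rho_{h'}$. Let $d$ be the reduced denominator of this common
fraction. Its distance from $y$ is less than $e^{-9L/2}$, so $d>M$.

For each bad $h$ we have $d\mid qh$ with $q\le M$, and hence
$\gcd(d,h)\ge d/M>1$. These greatest common divisors are pairwise coprime
divisors of $d$. If there are at least two of them, then $(d/M)^2\le d$. In that
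case $d\le M^2$, and their number is at most $\log_2d\le2\log_2M$.
\end{proof}

We iterate the lemma from large scales down to small ones. The result plays the
part of the average over scales in \cite{Ho1,Fi}.

\begin{lem}\label{lem:escape}
Let $L_0\ge L_*$, $L_j=(9/8)^jL_0$, $\ell\ge1$ and
$p\in\{1,2,\dots,\infty\}$. There is a random variable $\sigma$ with values in
the semigroup generated by $\{g_n:n\le p\}$ such that $\log\sigma\le8L_\ell$ and
\[
\pr\bigl(d_M(\sigma y)<e^{-4L_0}\bigr)\le
(1+2\log_2M)\Bigl(\kappa(L_0)+\frac\ell p\Bigr)
\]
for every $M\le e^{L_0}$ and every $y$ with $d_M(y)\ge e^{-4L_\ell}$.
\end{lem}

\begin{proof}
For $0\le j<\ell$ choose $h_j$ independently and uniformly among the
$\min(R(L_j),p)$ members of $\HH_{L_j}$ that are powers of some $g_n$ with
$n\le p$. Put $\sigma=h_0\cdots h_{\ell-1}$. Then
$\log\sigma\le\sum_{j<\ell}L_j\le8L_\ell$.

Multiply $y$ by $h_{\ell-1},h_{\ell-2},\dots,h_0$ in this order. Suppose that
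$d_M\ge e^{-4L_{j+1}}=e^{-9L_j/2}$ before the multiplication by $h_j$. By Lemma
\ref{lem:step}, $d_M\ge e^{-4L_j}$ after it, except with probability at most
$(1+2\log_2M)(1/R(L_j)+1/p)$. Now sum over $j$.
\end{proof}

\subsection{Information}

\begin{lem}\label{lem:info}
If $\mu$ is non-atomic and $\Sigma$-invariant, then
$\iota_N/\sqrt{\log N}\to\infty$ in $\mu$-probability as $N\to\infty$.
\end{lem}

\begin{proof}
Let $N$ be large, $L=\frac16\log N$ and $M=\lfloor e^L\rfloor$. Apply Lemma
\ref{lem:escape} with $L_0=L$ and $p=\infty$. Every value of $\sigma$ preserves
$\mu$, so
\[
\mu\{d_M<e^{-4L}\}\le\mu\{d_M<e^{-4L_\ell}\}+(1+3L)\kappa(L).
\]
The first term on the right tends to $0$ as $\ell\to\infty$, because $\mu$ has
no atoms. By \eqref{eq:kappa}, $d_M(x)\ge e^{-4L}$ with probability tending to
$1$ as $N\to\infty$.

For such $x$ we have $\|qx\|\ge e^{-4L}$ whenever $1\le q\le M$. So the points
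$\tau x$, $\tau\in\Sigma\cap[1,M]$, are $e^{-4L}$-separated. The arc
$T_\tau\A_N(x)$ lies within $M/N\le e^{-5L}$ of $\tau x$, and these arcs are
therefore disjoint. By invariance each has measure at least $\mu(\A_N(x))$. Thus
\[
\iota_N(x)\ge\log|\Sigma\cap[1,e^L]|.
\]
Finally, fix $C>0$ and let $k=\lfloor C\sqrt L\rfloor$. By \eqref{cond},
$k\log g_k=o(k^2)$, which is at most $L$ once $L$ is large. The products of
subsets of $\{g_1,\dots,g_k\}$ are then $2^k$ distinct elements of
$\Sigma\cap[1,e^L]$. Since $C$ is arbitrary, the lemma follows.
\end{proof}

The partitions $\A_N$ are not nested, but the information is almost monotone.

\begin{lem}\label{lem:mono}
For any measure $\mu$, any $N\le N'$ and any $n>0$,
\[
\int\log(n+\iota_N)\,d\mu\le\int\log(n+\iota_{N'})\,d\mu+\frac2n .
\]
\end{lem}

\begin{proof}
Each $I'\in\A_{N'}$ meets at most two intervals $I\in\A_N$. If
$\iota_N>\iota_{N'}+u$ on $I\cap I'$, then
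$\mu(I\cap I')\le\mu(I)<e^{-u}\mu(I')$. Hence
$\mu\{\iota_N>\iota_{N'}+u\}\le2e^{-u}$, and so
$\int(\iota_N-\iota_{N'})^+d\mu\le2$. Now use
$\log(n+a)-\log(n+b)\le(a-b)^+/n$ for $a,b\ge0$.
\end{proof}

\subsection{Boxes in dense sets (due to Erd\H{o}s)}

\begin{lem}\label{lem:box}
Let $V_1,\dots,V_K$ be sets with at most $V$ elements each, where $V$ is an
integer. Let $S\subset V_1\times\dots\times V_K$ satisfy
$(|S|/V^K)^{2^K}>K/V$. Then $S$ contains a product
$\prod_i\{v_i^0,v_i^1\}$ with $v_i^0\ne v_i^1$ for all $i$.
\end{lem}

\begin{proof}
Enlarge the $V_i$ so that $|V_i|=V$, and choose all the $v_i^0,v_i^1\in V_i$
independently and uniformly. One application of the Cauchy--Schwarz inequality
in each coordinate shows that $\prod_i\{v_i^0,v_i^1\}\subset S$ with probability
at least $(|S|/V^K)^{2^K}$. The probability that $v_i^0=v_i^1$ for some $i$ is
at most $K/V$.
\end{proof}

\section{Proof of theorem \ref{thm:cubes}}\label{sec:cubes}

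Fix $\mu,K,W,n_0$ as in the theorem, and put
\[
\Lambda=10^4,\qquad\lambda=2\Lambda^2,\qquad c=\frac1{4\lambda},\qquad
c_0=\frac c{10}.
\]
The proof depends on a large integer $n$, and $o(1)$ refers to $n\to\infty$.

\subsection{The choice of scale}

Let $N(n)=\lfloor e^{n^2}\rfloor$ and
\[
\Theta(n)=\int\log\bigl(n+\iota_{N(n)}\bigr)\,d\mu .
\]
This is finite and at least $\log n$. Hence infinitely many positive powers $n$
of $\Lambda$ satisfy
\begin{equation}\label{eq:good}
\Theta(\Lambda n)\ge\Theta(n)+\tfrac12\log\Lambda ,
\end{equation}
since otherwise $\Theta(n)\le\frac12\log n+O(1)$ along these powers. For the
rest of the section $n$ is a large power of $\Lambda$ satisfying
\eqref{eq:good}.

\subsection{Revealing the residues in a random order}

Let $r=\lambda n$. Since $R(n)/n\to\infty$, we can choose distinct
$h_1,\dots,h_r\in\HH_n$ coprime to $g_1\cdots g_{n_0}$. For
$J\subset\{1,\dots,r\}$ write $h_J=\prod_{i\in J}h_i$, and let
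$h=h_1\cdots h_r$. Let $x$ have distribution $\mu$, and define
\[
Z_J=\lfloor hx\rfloor\bmod h_J,\qquad Z_i=Z_{\{i\}} .
\]
By the Chinese remainder theorem, $Z_J$ is equivalent to $(Z_i)_{i\in J}$. Let
$I(J)$ be minus the logarithm of the probability of the observed value of $Z_J$.

The point $x_J=T_{h/h_J}x$ has distribution $\mu$, and
$Z_J=\lfloor h_Jx_J\rfloor$. Therefore
\begin{equation}\label{eq:law}
Z_J\text{ has distribution }\mu_{h_J},\qquad I(J)=\iota_{h_J}(x_J).
\end{equation}

Let $\pi$ be a uniformly random permutation of $\{1,\dots,r\}$, independent of
$x$. Put $J_j=\{\pi(1),\dots,\pi(j)\}$ and $X_j=I(J_j)$. Let $\F_j$ be the
$\sigma$-algebra generated by $\pi(i)$ and $Z_{\pi(i)}$ for $i\le j$. For
$0\le j<r$ define
\[
\xi_j=\min(X_{j+1}-X_j,\,2n),\qquad s_j=1+\E(\xi_j\mid\F_j),
\]
and for $0\le j\le r$ define
\[
Y_j=\sum_{i<j}\xi_i,\qquad A_j=\sum_{i<j}s_i .
\]
Thus $s_j$ is essentially the rate at which information arrives at time $j$.

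The increment $X_{j+1}-X_j$ is minus the logarithm of the conditional
probability of the observed value of $Z_{\pi(j+1)}$, given $\F_j$ and
$\pi(j+1)$. There are at most $e^n$ possible values, so
$\pr(X_{j+1}-X_j>u)\le e^{n-u}$. Consequently $0\le Y_j\le X_j$ and
\begin{equation}\label{eq:trunc}
\pr(X_j\ne Y_j\text{ for some }j)\le re^{-n},\qquad
\E(X_r-Y_r)\le re^{-n}.
\end{equation}

\begin{lem}\label{lem:super}
The sequence $(s_j)_{j<r}$ is a supermartingale. For $1\le j<r$ the variable
$U_j=js_j/A_j$ satisfies $\E U_j\le1$.
\end{lem}

\begin{proof}
The function $f(p)=\min(-p\log p,\,2np)$ is concave on $[0,1]$, and
\[
s_j=1+\frac1{r-j}\sum_{i\notin J_j}\sum_vf\bigl(\pr(Z_i=v\mid\F_j)\bigr).
\]
So $\E(s_{j+1}\mid\F_j)-1$ is the average, over ordered pairs of distinct
indices $i',i\notin J_j$, of
\[
\E\Bigl(\sum_vf\bigl(\pr(Z_i=v\mid\F_j,Z_{i'})\bigr)\Bigm|\F_j\Bigr).
\]
By Jensen's inequality this is at most $\sum_vf(\pr(Z_i=v\mid\F_j))$, which
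proves the first claim.

In particular $\E(s_j/s_i)\le1$ for $i\le j$. The inequality between the
arithmetic and harmonic means gives $U_j\le\frac1j\sum_{i<j}s_j/s_i$, and the
second claim follows.
\end{proof}

\begin{lem}\label{lem:rate}
We have $A_n/n\to\infty$ in probability, and $\pr(U_n\ge c)\ge c$ for large $n$.
\end{lem}

\begin{proof}
We first compare $Y_j$ with $A_j$. On $[0,1]$ we have $e^u\le1+2u$ and
$e^{-u}\le1-u/2$. Applying these to $u=\xi_i/2n$ and conditioning successively,
we get
\[
\E\exp\frac{Y_j-2A_j}{2n}\le1,\qquad\E\exp\frac{A_j-j-2Y_j}{4n}\le1 .
\]
Since $u^+\le e^u$,
\begin{equation}\label{eq:comp}
\E(Y_j-2A_j)^+\le2n,\qquad\E(A_j-j-2Y_j)^+\le4n .
\end{equation}
As $\log h_{J_n}\ge n^2/2$, Lemma \ref{lem:info} and \eqref{eq:law} show that
$X_n/n\to\infty$ in probability. By \eqref{eq:trunc} and \eqref{eq:comp} the
same is true of $A_n/n$.

Next, $h_{J_n}\le N(n)$ and $h\ge N(\Lambda n)$. Lemma \ref{lem:mono} and
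\eqref{eq:law} give
\begin{align*}
\E\log(n+X_n)&\le\Theta(n)+o(1),\\
\E\log(n+X_r)&\ge\int\log\bigl(n+\iota_{N(\Lambda n)}\bigr)\,d\mu-o(1)
=\Theta(\Lambda n)-o(1).
\end{align*}
The last equality holds because the logarithm of
$(\Lambda n+\iota_{N(\Lambda n)})/(n+\iota_{N(\Lambda n)})$ lies in
$[0,\log\Lambda]$ and tends to $0$ in probability, by Lemma \ref{lem:info}.

Using $A_r\ge n$, \eqref{eq:trunc} and \eqref{eq:comp}, we find
\[
\E\,\frac{n+X_r}{A_r}\le1+2+2+o(1)\le6,\qquad
\E\,\frac{A_n}{n+X_n}\le2+4=6 .
\]
By Jensen's inequality and \eqref{eq:good}, for large $n$,
\[
\E\log\frac{A_r}{A_n}\ge\tfrac12\log\Lambda-\log36-o(1)\ge1 .
\]

On the other hand, Lemma \ref{lem:super} gives
$\E(A_r\mid\F_n)\le A_n+rs_n=A_n(1+\lambda U_n)$. We use Jensen's inequality,
the bound $\log(1+u)\le\sqrt u$, and then the Cauchy--Schwarz inequality with
$\E U_n\le1$:
\[
1\le\E\log(1+\lambda U_n)\le\sqrt\lambda\;\E\sqrt{U_n}
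\le\sqrt\lambda\,\Bigl(\sqrt c+\sqrt{\pr(U_n\ge c)}\Bigr).
\]
Since $1/\sqrt\lambda=2\sqrt c$, this yields $\pr(U_n\ge c)\ge c$.
\end{proof}

\subsection{A stretch in which the rate is constant}

Given integers $k$ and $b$, divide the $Kb$ indices that follow $J_k$ into blocks
\[
B_i=J_{k+ib}\setminus J_{k+(i-1)b}\qquad(1\le i\le K).
\]

\begin{lem}\label{lem:aep}
Let $\gamma>0$ and let $P$ be a sufficiently large integer, depending on $\gamma$
and $K$. For all large $n$ put $b=\lfloor n/(2PK)\rfloor$. Then there is an
integer $k$ with $n/2\le k\le n-Kb$ such that, with probability at least $c/5$,
the variable $t=bs_k$ satisfies
\begin{align}
I(J_k\cup B_i)-I(J_k)&\le(1+\gamma)\,t\qquad(1\le i\le K),\label{eq:marg}\\
I(J_{k+Kb})-I(J_k)&\ge(1-\gamma)\,Kt .\label{eq:joint}
\end{align}
\end{lem}

\begin{proof}
Write $n'=n/2$. By Lemma \ref{lem:super} and Jensen's inequality, the numbers
$\theta_j=\E\sqrt{s_j/s_{n'}}$, $n'\le j\le n$, are non-increasing and lie in
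$[0,1]$. So one of the $P$ integers $k=n'+iKb$, $0\le i<P$, satisfies
\begin{equation}\label{eq:flat}
\theta_k-\theta_{k+Kb}\le1/P .
\end{equation}
Fix this $k$. Let $S$ be a large constant, to be chosen after $P$, and consider
the $\F_k$-measurable event
\[
G=\Bigl\{s_k\ge S\ \text{ and }\ s_k\ge\frac{c^3}{32}\,s_{n'}\Bigr\}.
\]

We claim that $\pr(G)\ge c/4$ for large $n$. By Lemma \ref{lem:rate}, $U_n\ge c$
with probability at least $c$. By Lemmas \ref{lem:super} and \ref{lem:rate} and
Markov's inequality, the three events
\[
U_{n'}>2/c,\qquad s_n>(8/c)s_k,\qquad A_n/n<8S/c^2
\]
have probabilities at most $c/2$, $c/8$ and $c/8$. If $U_n\ge c$ and none of
them occurs, then
\[
s_k\ge\frac c8\,s_n\ge\frac{c^2}8\cdot\frac{A_n}n\ge S,\qquad
s_{n'}\le\frac2c\cdot\frac{A_{n'}}{n'}\le\frac4c\cdot\frac{A_n}n ,
\]
so $G$ occurs. This proves the claim.

Let $k\le j\le k+Kb$ and $\rho=\sqrt{s_j/s_k}$. Since $\E(\rho^2\mid\F_k)\le1$,
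we have $\E((\rho-1)^2\mid\F_k)\le2\E(1-\rho\mid\F_k)$. Multiply by
$\sqrt{s_k/s_{n'}}$ and take expectations. By \eqref{eq:flat},
\[
\E\Bigl(\sqrt{s_k/s_{n'}}\,(\rho-1)^2\Bigr)\le2(\theta_k-\theta_j)\le2/P .
\]
On $G$ the weight $\sqrt{s_k/s_{n'}}$ is bounded below by an absolute constant.
The Cauchy--Schwarz inequality now gives, with an absolute constant $C$,
\begin{equation}\label{eq:stable}
\E\bigl(1_G\,|s_j/s_k-1|\bigr)\le\|1_G(\rho-1)\|_2\,\|\rho+1\|_2\le CP^{-1/2}.
\end{equation}

For $l\in\{b,Kb\}$ write
\[
Y_{k+l}-Y_k-ls_k=\sum_{j=k}^{k+l-1}\bigl(\xi_j-\E(\xi_j\mid\F_j)\bigr)
+\sum_{j=k}^{k+l-1}(s_j-s_k)-l .
\]
The first sum consists of martingale differences. As $0\le\xi_j\le2n$, its second
moment given $\F_k$ is at most $2n\sum_j\E(s_j\mid\F_k)\le2nls_k$. We divide by
$ls_k$ and use \eqref{eq:stable} and $l\ge n/(4PK)$ to obtain
\[
\E\Bigl(1_G\,\Bigl|\frac{Y_{k+l}-Y_k}{ls_k}-1\Bigr|\Bigr)\le
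\sqrt{\frac{8PK}S}+\frac C{\sqrt P}+\frac1S .
\]
Taking first $P$ and then $S$ large, we make the right side at most
$\gamma c/(40(K+1))$.

By Markov's inequality and \eqref{eq:trunc}, the probability that $G$ occurs and
\eqref{eq:joint} fails is at most $c/(40(K+1))+re^{-n}$. The same bound holds
for \eqref{eq:marg} with $i=1$. It then holds for every $i$, because given
$\F_k$ the pairs $(B_i,x)$ all have the same distribution. So all $K+1$
inequalities hold with probability at least $c/4-c/40-o(1)\ge c/5$.
\end{proof}

\subsection{Finding the cube}

Apply Lemma \ref{lem:aep} with $\gamma=1/(K2^{K+2})$ and $P\ge2W$. Fix a value of
$\pi$ given which \eqref{eq:marg} and \eqref{eq:joint} hold with probability at
least $c/5$. The sets $J=J_k$ and $B_i$ are now deterministic, and $t\ge b$ is a
function of $Z_J$. Put
\[
D=h_J,\qquad Q_i=h_{B_i},\qquad N=DQ_1\cdots Q_K .
\]
The factors $D,Q_1,\dots,Q_K$ are pairwise coprime and coprime to
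$g_1\cdots g_{n_0}$. Moreover $\log D\ge n^2/4$ and
$n/2\le\log Q_i\le n^2/(2P)$. So $W\le Q_i\le D^{1/W}$ for large $n$.

The inequalities \eqref{eq:marg} and \eqref{eq:joint} depend only on
$Z_{J_{k+Kb}}$, which has distribution $\mu_N$ by \eqref{eq:law}. They therefore
define a set $E'\subset\Z/N\Z$ with $\mu_N(E')\ge c/5$.

Let $\mu_N(E)\ge1-c_0$. Then $\mu_N(E\cap E')\ge c_0$. So there is a residue
class modulo $D$ whose conditional measure $\nu$ gives $E\cap E'$ mass at least
$c_0$. Identify this class with $\prod_i\Z/Q_i\Z$, and let $E''$ be its
intersection with $E\cap E'$. The value of $t$ is constant on the class.

By \eqref{eq:joint}, every point of $E''$ has $\nu$-mass at most
$e^{-(1-\gamma)Kt}$. Hence $|E''|\ge c_0e^{(1-\gamma)Kt}$. By \eqref{eq:marg},
the $i$th coordinate of every point of $E''$ has marginal mass at least
$e^{-(1+\gamma)t}$. Hence each coordinate projection of $E''$ has at most
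$V=\lfloor e^{(1+\gamma)t}\rfloor$ elements. Since $t\ge b\to\infty$, for large
$n$ we have
\[
\bigl(|E''|/V^K\bigr)^{2^K}\ge\bigl(c_0e^{-2\gamma Kt}\bigr)^{2^K}
=c_0^{2^K}e^{-t/2}>K/V .
\]
By Lemma \ref{lem:box}, $E''$ contains a product $\prod_i\{v_i^0,v_i^1\}$ with
$v_i^0\ne v_i^1$. In $\Z/N\Z$ this product is a $(Q_1,\dots,Q_K)$-cube, with
$u_i\equiv v_i^1-v_i^0\pmod{Q_i}$ and $u_i\equiv0\pmod{N/Q_i}$.\qed

\section{Proof of theorem \ref{thm:main}}\label{sec:main}

Suppose that $\mu$ is non-atomic and $\Sigma$-invariant, and that
$\hat\mu(m)\ne0$ for some $m\ge1$. The image of $\mu$ under $T_m$ is also
non-atomic and $\Sigma$-invariant, so we may assume that $m=1$. Put
$\epsilon=|\hat\mu(1)|$ and choose $|\zeta|=1$ with $\zeta\hat\mu(1)=\epsilon$.

We first arrange that the orbit averages are biased at most points. Let
$\mathcal C$ be the closed convex hull in $L^2(\mu)$ of the functions
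$x\mapsto e(\tau x)$, $\tau\in\Sigma$. Let $F$ be its unique element of least
norm. For $\sigma\in\Sigma$, composition with $T_\sigma$ is an isometry that maps
$\mathcal C$ into itself, so $F\circ T_\sigma=F$. Also $\int F\,d\mu=\hat\mu(1)$.
The set $\{\re\zeta F\ge\epsilon\}$ is therefore invariant modulo $\mu$ and has
positive measure.

Replace $\mu$ by its normalized restriction to this set. The new measure is
non-atomic and $\Sigma$-invariant, $F$ is still an $L^2$ limit of convex
combinations of the same functions, and
\[
\re\zeta F\ge\epsilon\qquad\text{almost everywhere.}
\]
Choose a random variable $\tau$, taking finitely many values in $\Sigma$, such
that $\Psi(x)=\E\,e(\tau x)$ satisfies
\begin{equation}\label{eq:approx}
\|\Psi-F\|_{L^2(\mu)}^2\le c_0\epsilon^2/4 .
\end{equation}
Let $\tau_*$ be the largest value of $\tau$. Choose $n_0$ so that all values of
$\tau$ are products of $g_1,\dots,g_{n_0}$.

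Next choose, in this order, $L_0\ge L_*$, $\eta=e^{-4L_0}$, $K$ and $W\ge4$ so
that
\[
\kappa(L_0)\le\frac\epsilon{32},\qquad
(\cos\pi\eta)^{K/2}\le\frac\epsilon{16},\qquad
W>\frac1\eta,\qquad 2\pi\tau_*W^{3-W}\le\frac\epsilon4 .
\]
Let $D,Q_1,\dots,Q_K,N$ be given by Theorem \ref{thm:cubes}, and put
$Q_*=\max_iQ_i$. With $L_j=(9/8)^jL_0$, let $\ell$ be the least integer such that
$e^{4L_\ell}\ge Q_*$. Then $\ell\ge1$ and $4L_\ell\le\frac98\log Q_*$. Take
$\sigma$ from Lemma \ref{lem:escape} with $p=\infty$, independent of $\tau$. It
satisfies $\sigma\le e^{8L_\ell}\le Q_*^3$. Consider the orbit average
\[
\Phi(x)=\E\,e(\sigma\tau x)=\E\,\Psi(\sigma x).
\]

Since $F$ and $\mu$ are invariant, $\|\Phi-F\|_2\le\|\Psi-F\|_2$. By
\eqref{eq:approx} and Chebyshev's inequality, $\re\zeta\Phi\ge\epsilon/2$ outside
a set of measure at most $c_0$. As $N\ge Q_*^W$ and $Q_*\ge W$,
\[
\bigl|\Phi(x)-\Phi(\lfloor Nx\rfloor/N)\bigr|\le
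\frac{2\pi\tau_*Q_*^3}N\le\frac\epsilon4 .
\]
Hence the set
\[
E=\{z\in\Z/N\Z:\ \re\zeta\Phi(z/N)\ge\epsilon/4\}
\]
has $\mu_N(E)\ge1-c_0$. By Theorem \ref{thm:cubes} it contains a cube
$\{z+\sum_i\omega_iu_i\}$.

Put $y_i=u_i/N$. This is a non-zero point of $\T$ with denominator dividing
$Q_i$. We average $\Phi$ over the $2^K$ vertices of the cube and discard the
phases:
\begin{equation}\label{eq:cos}
\frac\epsilon4\le\Bigl|\E\Bigl(e(\sigma\tau z/N)\prod_{i=1}^K
\frac{1+e(\sigma\tau y_i)}2\Bigr)\Bigr|
\le\E\prod_{i=1}^K|\cos(\pi\sigma\tau y_i)| .
\end{equation}
Every value of $\tau$ is coprime to $Q_i$, so
$\|\tau y_i\|\ge1/Q_*\ge e^{-4L_\ell}$. Lemma \ref{lem:escape} with $M=1$ gives
\[
\pr(\|\sigma\tau y_i\|<\eta)\le\kappa(L_0)\qquad(1\le i\le K).
\]
By Markov's inequality, the probability that $\|\sigma\tau y_i\|<\eta$ for more
than half of the indices $i$ is at most $2\kappa(L_0)$. The right side of
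\eqref{eq:cos} is thus at most
\[
2\kappa(L_0)+(\cos\pi\eta)^{K/2}\le\epsilon/8 ,
\]
a contradiction. So every non-atomic $\Sigma$-invariant measure has
$\hat\mu(m)=0$ for all $m\ne0$, and it is Lebesgue measure.\qed

\section{Proof of corollaries \ref{cor:class} and \ref{cor:sums}}\label{sec:cor}

Let $\mu$ be $\Sigma$-invariant. Each $T_g$ is finite-to-one, so it sends the
non-atomic part of $\mu$ to a non-atomic measure and the atomic part to an atomic
one. Both parts are therefore invariant. By Theorem \ref{thm:main} the first is a
multiple of Lebesgue measure. If $x$ is an atom, then
$\mu\{T_{g_1}^jx\}\ge\mu\{x\}$ for all $j$. So the $T_{g_1}$-orbit of $x$ is
finite and $x$ is rational. This proves Corollary \ref{cor:class}.

For Corollary \ref{cor:sums}, let $a_k$ attain the maximum, and let $\nu_k$ be
the uniform measure on $\{a_kh/q_k:h\in H_k\}$. It suffices to show that every
weak-* limit point $\nu$ of $(\nu_k)$ is Lebesgue measure. Since $\nu_k$ is
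invariant under $T_{g_n}$ for $n\le n_k$, and $n_k\to\infty$, the measure $\nu$
is $\Sigma$-invariant.

Fix $M$ and $L_0\ge\max(L_*,\log M)$. When $q_k>M$ we have $d_M\ge1/(Mq_k)$ on
the support of $\nu_k$. Choose $\ell=O(\log\log q_k)$ with
$e^{4L_\ell}\ge Mq_k$. Lemma \ref{lem:escape} with $p=n_k$, together with the
invariance of $\nu_k$, gives
\[
\nu_k\{d_M<e^{-4L_0}\}\le(1+2\log_2M)\bigl(\kappa(L_0)+o(1)\bigr).
\]
The set on the left is open, so its $\nu$-measure is at most
$(1+2\log_2M)\kappa(L_0)$. Letting $L_0\to\infty$, we see that $\nu$ gives no
mass to the rationals of denominator at most $M$. As $M$ is arbitrary, Corollary
\ref{cor:class} shows that $\nu$ is Lebesgue measure.\qed

\section{Exploring condition (\ref{cond})}\label{sec:explore}

For a semigroup $\Sigma$ generated by pairwise coprime integers $g_n$, and any
$s>0$, Rankin's bound reads
\begin{equation}\label{eq:rankin}
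|\Sigma\cap[1,N]|\le N^s\prod_{g_n\le N}(1-g_n^{-s})^{-1}.
\end{equation}

\subsection{The semigroup can be very thin}

Let $0<\beta<1$ and let $(g_n)$ be increasing primes with
$\log g_n\asymp n^\beta$. Then \eqref{cond} holds. If $\log g_n\ge an^\beta$ with
$a>0$, the logarithm of the product in \eqref{eq:rankin} is at most
\[
\int_0^\infty-\log\bigl(1-e^{-asu^\beta}\bigr)\,du=O(s^{-1/\beta}).
\]
Taking $s=(\log N)^{-\beta/(1+\beta)}$ gives
\[
|\Sigma\cap[1,N]|\le\exp\bigl(O\bigl((\log N)^{1/(1+\beta)}\bigr)\bigr).
\]
None of these semigroups has polynomial growth, and the exponent tends to $1/2$
as $\beta\to1$. The primes in the example of Problem \ref{prob} correspond to
$\beta=1/2$.

\subsection{Polynomial growth implies the condition}

Suppose that $\Sigma$ is generated by pairwise coprime integers, and that
$|\Sigma\cap[1,N]|\ge N^{2s}$ for some $0<s<1/2$ and all large $N$. Since
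$g_n\ge n+1$, the logarithm of the product in \eqref{eq:rankin} is
$O_s(R(\log N)^{1-s})$. Hence $R(L)$ is at least a constant multiple of
$L^{1/(1-s)}$ for large $L$. This means that $\log g_n=O(n^{1-s})$, so
\eqref{cond} holds.

\subsection{Where the argument stops}

Coprimality is used in Lemma \ref{lem:step}, and it makes the residues $Z_i$ into
coordinates that can be revealed in any order. The growth condition is used most
sharply in Section \ref{sec:cubes}. There the information in $n$ residues must be
much larger than the amount $n$ that one residue can carry. If $\log g_n$ is
comparable to $n$, the count in Lemma \ref{lem:info} only gives information of
the same order as $n$, and our proof of Lemma \ref{lem:aep} breaks down. We do
not know how to treat sequences of exponential growth.

\end{document}
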